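\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ub}{\mathbf u}
\newcommand{\ab}{\mathbf a}
\newcommand{\zb}{\mathbf z}
\newcommand{\nb}{\mathbf n}
\newcommand{\gb}{\mathbf g}
\newcommand{\xb}{\mathbf x}
\newcommand{\Ub}{\overline U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
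\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\,\mathrm d}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}

\title{On measurable coboundaries and the classification of\\ time-changes of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cohomological equation for unipotent flows on irreducible finite volume quotients of semisimple linear groups. If the generator of the flow is not a long root vector, we prove that every measurable solution with smooth data is square-integrable. Together with the rigidity theorem of Lindenstrauss and Wei, this classifies the smooth time-changes of these flows up to measurable isomorphism by an explicit spectral condition. In particular, the trivial time-changes lie in a closed subspace of infinite codimension. The main tool is a square-root bound for the $L^4$ norm of ergodic integrals, which comes from Fourier analysis on the cone. We also show that the regularity theorem fails for transvections acting on the space of unimodular lattices.
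\end{abstract}

\section{Introduction}

\subsection{Time-changes of unipotent flows.}
Let $G$ be a connected semisimple linear group without compact factors, with Lie algebra $\fg$. Let $\Gamma$ be an irreducible lattice in $G$, and $\mu$ the Haar probability measure on $M=\Gamma\backslash G$. A non-zero nilpotent element $U\in\fg$ generates the \emph{unipotent flow} $\phi^t(x)=x\ub^t$, where $\ub^t=\exp(tU)$.

Given a positive function $\alpha$ on $M$, the \emph{time-change} $\widetilde\phi^t$ is the flow generated by $\alpha^{-1}U$. It preserves the measure $\alpha\mu$. Smooth time-changes are the simplest parabolic perturbations of unipotent flows. They mix at a polynomial rate and have absolutely continuous spectrum \cite{Mar,FU,Sim,Rav1}. The unperturbed flow has these properties too, so the first question to ask is which time-changes are new flows, and when two of them are isomorphic.

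\subsection{Rigidity of time-changes.}
For horocycle flows, Ratner \cite{Rat86} proved that a measurable isomorphism between regular time-changes is affine up to a displacement along the orbits. Tang \cite{Tang} obtained a partial extension to $\SO(n,1)$. Artigiani, Flaminio and Ravotti \cite{AFR} treated general semisimple groups, under an assumption on the renormalisations of the graph joining. Lindenstrauss and Wei \cite{LW} then proved the result for every unipotent flow which is not loosely Kronecker, with no such assumption and no regularity of the time-change. Nguyen and Wei \cite{NW} have recently extended it beyond semisimple groups.

These theorems reduce the isomorphism problem to a cohomological one. Write
\[
S_tf(x)=\int_0^t f(x\ub^s)\D s .
\]
The function $f$ is a \emph{measurable coboundary} if there is a measurable \emph{transfer function} $g$ such that, for every $t$,
\begin{equation}\label{eq:cob}
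S_tf(x)=g(x\ub^t)-g(x)\qquad\text{for almost every }x .
\end{equation}
A time-change is isomorphic to the unperturbed flow exactly when $\alpha$, normalised to have mean one, differs from $1$ by a measurable coboundary. It remains to find out which smooth functions are measurable coboundaries.

\subsection{Measurable coboundaries.}
Square-integrable and smooth solutions of \eqref{eq:cob} can be studied by representation theory, see \cite{FF03,Ram,Wang}. A solution which is only measurable is invisible to these methods. For horocycle flows on compact quotients, the gap is closed by limit theorems for ergodic integrals \cite{FF03,BF,DS}: a measurable transfer function of a smooth function is continuous, see \cite[Lemma~1]{FF19} and \cite[Lemma~4.1]{FK}. By related arguments, Tang \cite{Tang} found non-trivial time-changes on those compact quotients of $\SO(n,1)$ whose Laplacian has an eigenvalue in $(0,1/4)$.

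Both results use isolated parts of the spectrum of the $\SL_2(\R)$ containing $\ub^t$. In larger groups this spectrum is typically continuous. One can still compute the $L^2$ norm of $S_Tf$, which is usually of order $\sqrt T$, but this norm could be carried by a set of vanishing measure. Theorem~\ref{thm:E} below shows that this does happen. We are not aware of any earlier example of a measurably non-trivial smooth time-change on a quotient of a simple group of higher rank.

\subsection{Statement of results.}
We complete $U$ to a basis of a subalgebra $\fs=\langle U,A,\Ub\rangle$ with
\[
[A,U]=U,\qquad [A,\Ub]=-\Ub,\qquad [U,\Ub]=2A .
\]
The space $[U,[U,\fg]]$ contains $U$. The element $U$ is called \emph{extremal} if
\[
[U,[U,\fg]]=\R U ,
\]
that is, if it is a long root vector of a simple factor of $\fg_\C$. In $\fsl_n(\R)$ the extremal elements are the nilpotent matrices of rank one. There are no extremal elements in $\mathfrak{so}(n,1)$ for $n\ge3$, nor in a complex Lie algebra viewed as a real one. An element with non-zero components in two simple factors is never extremal.

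Let $W^\infty(M)$ be the space of smooth functions all of whose derivatives along $\fg$ are in $L^2(M)$. Our main result is the following.

\begin{bigtheorem}\label{thm:A}
Assume that $U$ is not extremal. Let $f\in W^\infty(M)$ be a real-valued measurable coboundary, with transfer function $g$. Then $g\in L^2(M)$, and
\[
\|g-\mu(g)\|_2\le C\bigl(\|f\|_2+\|\Ub f\|_2+\|\Ub^2f\|_2\bigr),
\]
where $C$ depends only on $M$ and $\fs$.
\end{bigtheorem}

Let $m_f$ be the spectral measure of $f$ for the flow, so that $\langle f\circ\phi^t,f\rangle=\int e^{it\xi}\D m_f(\xi)$. By Theorem~\ref{thm:A}, $f$ is a measurable coboundary if and only if
\begin{equation}\label{eq:crit}
\int_\R \xi^{-2}\D m_f(\xi)<\infty,\qquad\text{or equivalently}\qquad \sup_T\|S_Tf\|_2<\infty .
\end{equation}
If $t\langle f\circ\phi^t,f\rangle$ is integrable, this is the single condition $\int_\R\langle f\circ\phi^t,f\rangle\D t=0$.

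We call a time-change $\alpha$ \emph{good} if $\alpha\in W^\infty(M)$, $\mu(\alpha)=1$, and both $\alpha$ and $\alpha^{-1}$ are bounded. Given two triples $(G_i,\Gamma_i,U_i)$ as above, an \emph{affine conjugacy} is a map $\Psi(\Gamma_1\xb)=\Gamma_2\overline\gb\varpi(\xb)$, where $\varpi\colon G_1\to G_2$ is an isomorphism with $\varpi(\ub_1^t)=\ub_2^t$ and $\overline\gb\varpi(\Gamma_1)\overline\gb^{-1}=\Gamma_2$. After dividing by a finite central subgroup, we can and do assume that $G_i$ acts faithfully on $M_i$.

\begin{bigtheorem}\label{thm:B}
Assume that $U_1$ is not extremal, and let $\alpha_i$ be good time-changes on $M_i$. The flows $\widetilde\phi_1^t$ and $\widetilde\phi_2^t$ are measurably isomorphic if and only if there is an affine conjugacy $\Psi$ such that $f=\alpha_1-\alpha_2\circ\Psi$ satisfies \eqref{eq:crit}. Every measurable isomorphism has the form $\psi(x)=\Psi(x)\ub_2^{\tau(x)}$, for such a $\Psi$ and some $\tau\in L^2(M_1)$.
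\end{bigtheorem}

We say that a time-change is \emph{trivial} if it is measurably isomorphic to a unipotent flow on some quotient of the above kind.

\begin{bigcorollary}\label{thm:C}
Assume that $U$ is not extremal. The measurable coboundaries form a closed subspace of infinite codimension in $W^\infty(M)$, and the non-trivial time-changes are open and dense among the good ones. Moreover, a non-constant good time-change which is invariant under the rotation group $\exp\R(U-\Ub)$ is never trivial.
\end{bigcorollary}

The last statement applies, for instance, to every non-constant good time-change pulled back from $\Gamma\backslash G/K$, where $K$ is a maximal compact subgroup containing the rotation group.

The key step in the proof of Theorem~\ref{thm:A} is the following estimate, which gives square-root cancellation in $L^4$ with no loss.

\begin{bigtheorem}\label{thm:D}
Let $Z\in[U,[U,\fg]]$ commute with $U$. Let $f\colon M\to\C$ be of class $C^1$, bounded, with bounded first derivatives. Assume that there is a compact set $\Xi\subset\R\setminus\{0\}$ which contains, for every $x$, the support of the Fourier transform of $s\mapsto f(x\exp(sZ))$. Then
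\[
\|S_Tf\|_{4}\le C_f\sqrt T\qquad\text{for all }T>0 .
\]
\end{bigtheorem}

Finally, the assumption on $U$ in Theorem~\ref{thm:A} cannot be dropped.

\begin{bigtheorem}\label{thm:E}
Let $M=\SL_n(\Z)\backslash\SL_n(\R)$, with $n\ge2$, and let $U$ be a nilpotent matrix of rank one. There is a measurable coboundary $f\in W^\infty(M)$ with no locally integrable transfer function. For $n=2$, it has compact support.
\end{bigtheorem}

Thus, on the space of unimodular lattices, the conclusion of Theorem~\ref{thm:A} holds if and only if $U$ has rank at least two. We do not know whether it holds for all extremal elements when $M$ is compact.

\subsection*{Outline of the paper.}
In \S\ref{sec:prelim} we choose a direction $Z$ commuting with $U$, and we split the ergodic integrals according to the spectrum of the Casimir operator of $\fs$. Theorem~\ref{thm:D} is proved in \S\ref{sec:fourth}. In \S\ref{sec:principal} we use it to show that the principal series component of a measurable coboundary has bounded ergodic integrals. The other components are treated in \S\ref{sec:main}, which completes the proof of Theorem~\ref{thm:A}. Theorem~\ref{thm:B} and Corollary~\ref{thm:C} are deduced in \S\ref{sec:tc}, and Theorem~\ref{thm:E} is proved in \S\ref{sec:example}. Appendix~\ref{sec:app} contains the proof of a lemma on Lie algebras.

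\section{Preliminaries}\label{sec:prelim}

\subsection{Representations and spectral gap.}
The group $G$ acts on $L^2(M)$ by $\pi(\gb)f(x)=f(x\gb)$, and $L^2_0(M)$ is the subspace of functions of mean zero. We use the same notation in any unitary representation $(\pi,\cH)$ of a subgroup containing $\ub^t$. Thus $S_Tf=\int_0^T\pi(\ub^t)f\D t$, and $\cH^\infty$ is the space of smooth vectors. The symbol $\cS$ denotes a Sobolev norm of sufficiently high order, which may change from line to line.

If $\|S_Tf\|\le C$ for all $T>0$, then any weak limit $h$ of $-T^{-1}\int_0^TS_tf\D t$ satisfies
\begin{equation}\label{eq:GH}
\pi(\ub^t)h-h=S_tf,\qquad \|h\|\le C .
\end{equation}

Let $\ab^s=\exp(sA)$ and $\overline\ub^t=\exp(t\Ub)$, and let $G_\fs$ be the connected subgroup with Lie algebra $\fs$. It is isomorphic to $\SL_2(\R)$ or $\mathrm{PSL}_2(\R)$. The Casimir operator
\[
\Omega=A^2-A+U\Ub
\]
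is essentially self-adjoint in every unitary representation of $G_\fs$. It takes values in $(-\infty,-1/4]$ on the principal series and the limits of discrete series, in $(-1/4,0)$ on the complementary series, and in $\{0\}\cup[3/4,\infty)$ on the discrete series.

Since $\Gamma$ is irreducible, non-compact closed subgroups of $G$ have no invariant vectors in $L^2_0(M)$, and this representation has a strong spectral gap, see \cite[p.~285]{KS} and \cite{KM}. Hence one of its tensor powers is tempered \cite{Cow,CHH}, and so its restriction to $G_\fs$ has no almost invariant vectors. We use two consequences. First,
\begin{equation}\label{eq:poincare}
\|\varphi\|\le C\sup_{|t|\le1}\bigl(\|\pi(\ub^t)\varphi-\varphi\|+\|\pi(\overline\ub^t)\varphi-\varphi\|\bigr),\qquad \varphi\in L^2_0(M).
\end{equation}
Second, there is $\delta\in(0,1/4)$ such that the identity of $L^2_0(M)$ is the sum of the spectral projections
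\begin{equation}\label{eq:proj}
E_{\rm p},\quad E_{\rm c},\quad E_0,\quad E_{\rm d}
\end{equation}
of $\Omega$ onto $(-\infty,-1/4)$, $[-1/4,-\delta]$, $\{0\}$ and $[3/4,\infty)$ respectively.

\subsection{An auxiliary subgroup.}
The following lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:H}
If $U$ is not extremal, there is a subalgebra $\fh\supset\fs$ of one of the following types:
\begin{enumerate}
\item[\rm(I)] $\fh=\fsl_2(\R)\oplus\fsl_2(\R)$, and $\fs$ is the diagonal;
\item[\rm(II)] $\fh\ne\fs$ is simple of real rank one, and $\ad A$ has integer eigenvalues on $\fh$;
\item[\rm(III)] $\fh$ is simple of real rank at least two, and $(\ad U)^3\fh\neq0$.
\end{enumerate}
\end{lemma}

Let $H$ be the connected subgroup with Lie algebra $\fh$. Let $w\ge1$ be the largest eigenvalue of $\ad A$ on $\fh$, and choose an eigenvector $Z\notin\R U$ for it. In type (I) we take for $Z$ the first component of $U$. By the representation theory of $\fsl_2(\R)$, there are $Y_1,Y_2\in\fh$ such that
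\begin{equation}\label{eq:chain}
[U,Y_2]=Y_1,\qquad [U,Y_1]=Z,\qquad [U,Z]=0 .
\end{equation}
The element $Z$ is nilpotent. We write $\zb^s=\exp(sZ)$.

\subsection{The variance.}

\begin{lemma}\label{lem:shear}
There are $N\ge2$ and $C>0$ such that, in every unitary representation of $H$,
\[
|\langle\pi(\ub^t)Z^Nf,\varphi\rangle|\le C(1+|t|)^{-2}\cS(f)\cS(\varphi),\qquad f,\varphi\in\cH^\infty .
\]
\end{lemma}

\begin{proof}
From $\Ad(\ub^t)Y_1=Y_1+tZ$ we get
\[
t\langle\pi(\ub^t)Zf,\varphi\rangle=\langle\pi(\ub^t)Y_1f,\varphi\rangle+\langle\pi(\ub^t)f,Y_1\varphi\rangle .
\]
Choose $N$ with $(\ad Z)^{N-1}=0$. Then $Y_1Z^{N-1}$ is a left multiple of $Z$ in the enveloping algebra, that is, it has the form $ZD$. So, after applying the identity to $Z^{N-1}f$, we can apply it again to both terms on the right.
\end{proof}

For $\psi\in Z^N\cH^\infty$ and $\varphi\in\cH^\infty$ we can therefore define
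\[
\sigma(\psi,\varphi)=\int_\R\langle\pi(\ub^t)\psi,\varphi\rangle\D t=\lim_{T\to\infty}\frac1T\langle S_T\psi,S_T\varphi\rangle .
\]
This is a non-negative Hermitian form on $Z^N\cH^\infty$, and
\begin{equation}\label{eq:L2}
\|S_TZ^Nf\|\le C\sqrt T\,\cS(f).
\end{equation}
Since $\Ad(\ub^t)A=A-tU$, an integration by parts in $t$ gives the second of the relations
\begin{equation}\label{eq:sigma}
\sigma(Z\psi,\varphi)=-\sigma(\psi,Z\varphi),\qquad \sigma(A\psi,\varphi)=\sigma(\psi,(1-A)\varphi).
\end{equation}

\subsection{Renormalised ergodic integrals.}
Let $f$ be a smooth vector of a unitary representation of $G_\fs$, and set
\[
K_f(s)=\pi(\ab^{-s})S_{e^s}f=e^sS_1\pi(\ab^{-s})f .
\]
We study $K_f$ through a differential equation, a method which goes back to Ratner \cite{Rat87} and Burger \cite{Bur}, see also \cite{Rav2}. We have $K_f'=K_{(1-A)f}$. Hence $K_f''-K_f'=K_{(\Omega-U\Ub)f}$, that is,
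\begin{equation}\label{eq:ode}
K_f''-K_f'-\Omega K_f=r_f,\qquad r_f(s)=-(\pi(\ub^1)-1)\pi(\ab^{-s})\Ub f .
\end{equation}
Note that $\|r_f\|\le2\|\Ub f\|$ and $r_f'=r_{(1-A)f}$. The characteristic roots are $1/2\pm\nu$, where $\nu=(\Omega+1/4)^{1/2}$.

\begin{lemma}\label{lem:ode}
Assume that the spectrum of $\Omega$ is contained in a compact set $J$.
\begin{enumerate}
\item[\rm(a)] If $J\subset(-\infty,-\delta]$, with $0<\delta\le1/4$, then $\|K_f(s)-\Phi_f(s)\|\le C_\delta\|\Ub f\|$ for all $s$, where
\[
\Phi_f(s)=e^{s/2}\bigl(\cosh(\nu s)v+\nu^{-1}\sinh(\nu s)v'\bigr)
\]
and the vectors $v,v'$ depend linearly on $f$. Moreover, $\Phi_{(1-A)f}=\Phi_f'$.
\item[\rm(b)] If $J\subset[3/4,\infty)$, then $\|K_f(s)\|\le4\|\Ub f\|$ for all $s$.
\item[\rm(c)] If $J=\{0\}$ and there are no $\ub^t$-invariant vectors, then $\|K_f(s)\|=O(1+s)$ for $s\ge0$. The vector $\Lambda f=-(A+1)^{-1}\Ub f$ is smooth, and
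\[
U\Lambda f=(A-1)f,\qquad \|\Lambda f\|\le\|\Ub f\|,\qquad \|\Ub\Lambda f\|\le\|\Ub^2f\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) we have $|\re\nu|\le1/2-\eta$, with $\eta=\eta(\delta)>0$. The function
\[
\int_0^\infty e^{-\tau/2}\nu^{-1}\sinh(\nu\tau)\,r_f(s+\tau)\D\tau
\]
solves \eqref{eq:ode}, and its kernel has norm at most $\tau e^{-\eta\tau}$. We let $\Phi_f$ be the difference between $K_f$ and this solution.

In case (b) we have $\nu\ge1$. The function $-\int_\R(2\nu)^{-1}e^{-\tau/2-\nu|\tau|}r_f(s+\tau)\D\tau$ solves \eqref{eq:ode} and is bounded by $4\|\Ub f\|$. Its difference with $K_f$ is a solution of the homogeneous equation which is $O(1+e^s)$ on $\R$. It vanishes, because $1/2+\nu>1$ and $1/2-\nu<0$.

In case (c), the mean ergodic theorem gives $K_f'=K_{(1-A)f}=o(e^s)$. Therefore
\[
K_{(1-A)f}(s)=-\int_0^\infty e^{-\tau}r_f(s+\tau)\D\tau=-(\pi(\ub^1)-1)\pi(\ab^{-s})\Lambda f .
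\]
So $K_f'$ is bounded, and $S_t(A-1)f=(\pi(\ub^t)-1)\Lambda f$ for all $t>0$, which gives $U\Lambda f=(A-1)f$. For every $j\ge0$ we have
\[
\Ub^j\Lambda f=-\int_0^\infty e^{-(j+1)\tau}\pi(\ab^{-\tau})\Ub^{j+1}f\D\tau\in\cH .
\]
This proves the two bounds. Since $U\Lambda f$ and $(A+1)\Lambda f$ are smooth, it also shows that all the derivatives $\Ub^jA^kU^l\Lambda f$ lie in $\cH$.
\end{proof}

\section{The fourth moment of ergodic integrals}\label{sec:fourth}

In this section we prove Theorem~\ref{thm:D}. Here $Z$ is as in its statement. It belongs to the sum of the positive eigenspaces of $\ad A$, so it is nilpotent, and there are $Y_1,Y_2\in\fg$ satisfying \eqref{eq:chain}.

\subsection{Comments on the proof.}
Moving the initial point in the directions $Z$, $Y_1$, $Y_2$ bends its orbit into a parabola in the plane spanned by $U$ and $Z$. As a function of the three coefficients of this parabola, the ergodic integral has its Fourier transform on a cone. The sharp $L^4$ square function estimate for the cone is due to Guth, Wang and Zhang \cite{GWZ}. It loses a factor $T^\eps$, which we cannot afford, but we borrow from their proof the idea of working on a thin slice of the cone. On such a slice the argument of Fefferman and C\'ordoba \cite{Fef,Cor} handles the first few scales with an absolute constant. For the other scales we use a Whitney decomposition, as in \cite{TVV}, and a new family of parabolas at each scale. This produces summable gains.

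\subsection{Reduction to a flat model.}
Let $k=2^{q_0}$ be an absolute constant, to be chosen at the end. For $\chi\in L^1(\R)$ we write
\[
\chi*f=\int_\R\chi(s)\pi(\zb^s)f\D s,\qquad \widehat\chi(\omega)=\int_\R\chi(s)e^{is\omega}\D s .
\]
If $\chi$ is a Schwartz function, then $\chi*f$ and its first derivatives are bounded, because $\Ad(\zb^s)$ grows polynomially. Using a partition of unity on $\Xi$, and multiplying $Z,Y_1,Y_2$ by a constant, we may thus assume that
\[
\Xi=[1,1+k^{-2}] .
\]
In this section $C$ denotes absolute constants, while $C_f$ may depend on $f$, $k$ and the elements in \eqref{eq:chain}. Let $\gamma(r)=(1,r,r^2)$. For $L\ge1$ and $p=(p_0,p_1,p_2)\in\R^3$, set
\[
\nb_L(p)=\exp\bigl(p_0Z-L^{-1}p_1Y_1+2L^{-2}p_2Y_2\bigr).
\]

\begin{lemma}\label{lem:flat}
There is $m\ge1$, depending only on $\fg$, such that for all $x\in M$, $p\in\R^3$ and $t\in[0,L]$,
\[
\bigl|f(x\nb_L(p)\ub^t)-f(x\ub^t\zb^{\,p\cdot\gamma(t/L)})\bigr|\le C_f(1+|p|)^m/L .
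\]
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, $\ub^{-t}\nb_L(p)\ub^t=\exp(X+X')$, where $X=(p\cdot\gamma(t/L))Z$ and $\|X'\|\le C_f|p|/L$. Since $Z$ is nilpotent, $\|e^{r\ad X}\|\le\lambda:=C_f(1+|p|)^{m-1}$ for $|r|\le1$. Suppose that $\lambda\|\ad X'\|\le1$. Gronwall's inequality gives $\|e^{r\ad(X+\theta X')}\|\le e\lambda$ for $|r|,|\theta|\le1$. Hence the path $\theta\mapsto\exp(X+\theta X')$, $\theta\in[0,1]$, has length at most $e\lambda\|X'\|$ in the left-invariant metric, and the estimate follows. If $\lambda\|\ad X'\|>1$, it follows from the boundedness of $f$.
\end{proof}

Fix a Schwartz function $\zeta$ on $\R^3$ with $\|\zeta\|_4=1$ and Fourier transform supported in the unit ball. For $R\ge1$ let $\zeta_R(p)=R^{-3/4}\zeta(p/R)$. Given an interval $I\subset[0,L]$, define
\[
F_I(x)=\int_If(x\ub^t)\D t,\qquad \Theta_I(x,p)=\zeta_R(p)\int_If(x\ub^t\zb^{\,p\cdot\gamma(t/L)})\D t .
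\]
We will use three facts.
\begin{enumerate}
\item[(i)] For each $x$, the Fourier transform of $\Theta_I(x,\cdot)$ is supported within distance $1/R$ of the set $\{\xi\gamma(r):\xi\in\Xi,\ r\in I/L\}$.
\item[(ii)] By Lemma~\ref{lem:flat}, $\Theta_I$ differs from $\zeta_R(p)F_I(x\nb_L(p))$ by at most $C_fR^m$ in the norm of $L^4(M\times\R^3)$.
\item[(iii)] The map $(x,p)\mapsto x\nb_L(p)$ sends the measure $|\zeta_R(p)|^4\D\mu\D p$ to $\mu$.
\end{enumerate}

\subsection{Two orthogonality estimates.}
Let $\mathcal P_q$ be the partition of $[0,T]$ into $2^q$ equal intervals, and put
\[
B(\ell)=\ell^{-1}\|S_\ell f\|_4^2 .
\]
We have to show that $B$ is bounded.

\begin{lemma}\label{lem:CF}
For $T\ge1$ we have $\|S_Tf\|_4^2\le C\bigl\|\sum_{I\in\mathcal P_{q_0}}|F_I|^2\bigr\|_2+C_f$.
\end{lemma}

\begin{proof}
Take $L=T$ and $R=k^2$. Suppose that $\omega=(\omega_0,\omega_1,\omega_2)$ is in the Fourier support of $\Theta_I\Theta_{I'}$. By (i) and the choice of $\Xi$, there are $r\in I/L$ and $r'\in I'/L$ with
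\[
\omega_1=r+r'+O(k^{-2}),\qquad 2\omega_2-\omega_1^2=(r-r')^2+O(k^{-2}).
\]
So $\omega$ determines the pair $\{r,r'\}$ up to $O(1/k)$, and these supports have overlap at most $C$. By Plancherel's theorem,
\[
\int_{\R^3}\Bigl|\sum_I\Theta_I\Bigr|^4\D p\le C\int_{\R^3}\Bigl(\sum_I|\Theta_I|^2\Bigr)^2\D p .
\]
We integrate over $M$ and use (ii) and (iii).
\end{proof}

\begin{lemma}\label{lem:whitney}
Let $\ell\ge1$, $I_i=[(i-1)\ell,i\ell]$ and $d\in\{2,3\}$. For every $j\ge1$ and $\mathcal A\subset\{1,\dots,j\}$,
\[
\Bigl\|\sum_{i\in\mathcal A}F_{I_i}\overline{F_{I_{i+d}}}\Bigr\|_2\le C\sqrt j\,\bigl(\ell B(\ell)+C_fj^{4m+1}\bigr).
\]
\end{lemma}

\begin{proof}
Take $L=(j+3)\ell$ and $R=10(j+3)^2$. To each $\omega\in\R^3$ we associate the polynomial $Q_\omega(c)=\omega_2-2c\omega_1+c^2\omega_0$. Suppose that $\omega$ is in the Fourier support of $\Theta_{I_i}\overline{\Theta_{I_{i+d}}}$. By (i), there are $\xi,\xi'\in\Xi$, $r\in I_i/L$ and $r'\in I_{i+d}/L$ such that
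\[
\bigl|Q_\omega(c)-\xi(r-c)^2+\xi'(r'-c)^2\bigr|\le5/R,\qquad c\in[0,1].
\]
Since $r'-r\ge1/(j+3)$, we get $Q_\omega(r)<0<Q_\omega(r')$. Thus $Q_\omega$ is not zero and has a root in the convex hull of $I_i/L$ and $I_{i+d}/L$. It has at most two roots, so $\omega$ belongs to at most ten of these supports.

Let $b=\|S_\ell f\|_4$, and let $\epsilon=C_fj^{2m}$ be the error in (ii). By Plancherel's theorem and H\"older's inequality,
\[
\Bigl\|\sum_{i\in\mathcal A}\Theta_{I_i}\overline{\Theta_{I_{i+d}}}\Bigr\|_{L^2(M\times\R^3)}\le\sqrt{10j}\,(b+\epsilon)^2 .
\]
By (ii) and (iii), the norm we want to estimate exceeds this one by at most $j\epsilon(2b+\epsilon)$. The total is at most $C\sqrt j(b^2+j\epsilon^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}.}
Let $\ell_0\ge1$ be a constant to be chosen, and let $T\ge2k\ell_0$. Write $\ell_q=2^{-q}T$, and define $q_1>q_0$ by $\ell_0\le\ell_{q_1}<2\ell_0$. For $q\ge q_0$, let
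\[
\Sigma_q=\sum F_I\overline{F_{I'}},
\]
where the sum is over the ordered pairs $I,I'\in\mathcal P_q$ which are equal or adjacent, and lie in the same interval of $\mathcal P_{q_0}$. Then
\[
\Sigma_{q_0}=\sum_{I\in\mathcal P_{q_0}}|F_I|^2,\qquad \|\Sigma_{q_1}\|_\infty\le6\ell_0T\|f\|_\infty^2 .
\]
The difference $\Sigma_{q-1}-\Sigma_q$ is a sum of products $F_I\overline{F_{I'}}$, over some pairs in $\mathcal P_q$ whose indices differ by $2$ or $3$.

Let $\beta=1/(4m+1)$ and $j=\min\{2^q,\lfloor\ell_q^\beta\rfloor\}$. We group the pairs according to their smaller index, into at most $2^{q+1}/j$ runs of at most $j$ consecutive indices. By the invariance of $\mu$, Lemma~\ref{lem:whitney} applies to each run. As $j^{4m+1}\le\ell_q$, we obtain for $q_0<q\le q_1$
\[
\|\Sigma_{q-1}-\Sigma_q\|_2\le C\,\frac{2^q}{\sqrt j}\,\ell_q\bigl(B(\ell_q)+C_f\bigr)\le CT\bigl(2^{-q/2}+\ell_q^{-\beta/2}\bigr)\bigl(B(\ell_q)+C_f\bigr).
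\]
Let $B^*(T)=\sup_{0<\ell\le T}B(\ell)$, which is at most $T\|f\|_\infty^2$. Summing over $q$ and using Lemma~\ref{lem:CF}, we get
\[
B(T)\le C\Bigl(2^{-q_0/2}+\frac{\ell_0^{-\beta/2}}{1-2^{-\beta/2}}\Bigr)\bigl(B^*(T)+C_f\bigr)+C_f\ell_0 .
\]
Since $C$ is absolute, we can choose an absolute $q_0$, and then $\ell_0$, so that the coefficient of $B^*(T)$ is at most $1/2$. For $T<2k\ell_0$ we have the trivial bound $B(T)\le2k\ell_0\|f\|_\infty^2$. It follows that $B^*(T)\le B^*(T)/2+C_f\ell_0$ for all $T$, and $B$ is bounded.\qed

\section{The principal series}\label{sec:principal}

From now until the end of \S\ref{sec:main}, $U$ is not extremal, $H$ and $Z$ are as in \S\ref{sec:prelim}, and $f\in W^\infty(M)$ is a real-valued measurable coboundary with transfer function $g$. By \eqref{eq:cob}, the family $(S_Tf)_{T>0}$ is bounded in measure. In particular $\mu(f)=0$. This section is devoted to the following result.

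\begin{proposition}\label{prop:principal}
We have $\|S_TE_{\rm p}f\|\le C\|\Ub f\|$ for all $T>0$, with an absolute constant $C$.
\end{proposition}

\subsection{Vanishing of the variance.}

\begin{lemma}\label{lem:var}
We have $\sigma(Z^{N+1}f,Z^{N+1}f)=0$.
\end{lemma}

\begin{proof}
Let $\psi=Z^Nf$. The function $s\mapsto\sigma(\pi(\zb^s)\psi,\psi)$ is smooth and positive definite, so it equals $\int e^{is\omega}\D\varrho(\omega)$ for a finite measure $\varrho$. By \eqref{eq:L2} and dominated convergence, for every $\chi\in L^1(\R)$,
\begin{equation}\label{eq:rho}
\lim_{T\to\infty}\frac1T\|S_T(\chi*\psi)\|^2=\int|\widehat\chi|^2\D\varrho .
\end{equation}
Fix $h>0$. The function $f_h=(\pi(\zb^h)-1)^{N+1}f$ is a measurable coboundary, since $\zb^h$ commutes with the flow. It equals $\chi_h*\psi$, where $\chi_h\in L^1(\R)$ and
\[
\widehat{\chi_h}(\omega)=(e^{ih\omega}-1)^{N+1}(i\omega)^{-N}.
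\]

Let $\eps>0$. Since $\widehat{\chi_h}$ is bounded and vanishes at $0$, there is $\chi$ with $\widehat\chi\in C_c^\infty(\R\setminus\{0\})$ and $\|\widehat\chi-\widehat{\chi_h}\|_{L^2(\varrho)}<\eps$. By \eqref{eq:L2}, there is $f_1\in C_c^\infty(M)$ such that $\|S_T(\chi*Z^N(f-f_1))\|\le\eps\sqrt T$ for all $T$. The function $\varphi=\chi*Z^Nf_1$ satisfies the assumptions of Theorem~\ref{thm:D}, and $\|S_T(f_h-\varphi)\|\le2\eps\sqrt T$ for large $T$.

The measure of the set $X_T=\{|S_Tf_h|>\eps\sqrt T\}$ tends to zero. By H\"older's inequality and Theorem~\ref{thm:D},
\[
\|S_Tf_h\|_2\le\eps\sqrt T+\|S_T(f_h-\varphi)\|_2+\mu(X_T)^{1/4}\|S_T\varphi\|_4\le(3\eps+o(1))\sqrt T .
\]
As $\eps$ is arbitrary, \eqref{eq:rho} shows that $\widehat{\chi_h}=0$ $\varrho$-almost everywhere. This holds for every $h$, so $\varrho$ is supported at $0$. Hence $\sigma(Z\psi,Z\psi)=\int\omega^2\D\varrho=0$.
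\end{proof}

\subsection{Decay of matrix coefficients.}
Lemma~\ref{lem:var} says nothing about the part of $f$ at frequency zero in the direction $Z$. The next lemma will show that this part does not contribute to the principal series.

\begin{lemma}\label{lem:decay}
Let $(\pi,\cH)$ be an irreducible unitary representation of $H$ which is non-trivial on each simple factor. There are a non-zero polynomial $P$ with real roots, and a bounded function $\epsilon(s)$ tending to zero as $s\to+\infty$, such that
\[
\int_\R|\langle\pi(\ub^t\zb^s)P(A)v,\varphi\rangle|\D t\le\epsilon(s)\cS(v)\cS(\varphi),\qquad v,\varphi\in\cH^\infty .
\]
\end{lemma}

We use the following known facts.
\begin{enumerate}
\item[(1)] In a non-trivial irreducible unitary representation of a non-compact simple group, the matrix coefficients of smooth vectors decay exponentially along the Weyl chamber. In a tempered representation they are bounded by the Harish-Chandra function, times Sobolev norms \cite{Cow,CHH}.
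\item[(2)] If $H$ is simple, linear and of real rank at least two, and $\pi$ has no invariant vectors, then $|\langle\pi(\gb)v,\varphi\rangle|\le C_\eps\|\Ad\gb\|^{-1/2+\eps}\cS(v)\cS(\varphi)$. This is Oh's bound \cite[Theorem~1.1]{Oh} for the system consisting of the highest root.
\item[(3)] A non-tempered irreducible unitary representation of a simple group of real rank one has real infinitesimal character. This follows from the Langlands classification and \cite[Theorem~16.6]{Kna}.
\item[(4)] Let $\fn\subset\fh$ be the sum of the positive eigenspaces of $\ad A$. If $\pi$ has real infinitesimal character, there is a non-zero polynomial $P$ with real roots such that $\pi(P(A))=\sum_i\pi(X_iD_i)$, with $X_i\in\fn$ and $D_i$ in the complex enveloping algebra of $\fh$.
\end{enumerate}
Fact (4) is the argument of Casselman and Osborne \cite{CO}. The polynomial $\prod_{\mathsf w}(y-\mathsf wA)$, where $\mathsf w$ runs over the complex Weyl group, has invariant coefficients and vanishes at $y=A$. Through the Harish-Chandra homomorphism, this gives (4) with $P(y)=\prod_{\mathsf w}(y-c-\chi_\pi(\mathsf wA))$. Here $\chi_\pi$ is the infinitesimal character and $c=\pm\frac12\operatorname{tr}(\ad A|_\fn)$.

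\begin{proof}[Proof of Lemma~\ref{lem:decay}]
We omit the Sobolev norms from the estimates.

\emph{Type} (I). Write $U=U'+U''$ and $A=A'+A''$, so that $Z=U'$. The representation is a tensor product, and by (1)
\[
|\langle\pi(\ub^t\zb^s)v,\varphi\rangle|\le C(1+|t+s|)^{-\eta'}(1+|t|)^{-\eta''},\qquad \eta',\eta''>0 .
\]
If $\eta'+\eta''>1$, the integral over $t$ is a convolution of functions in conjugate spaces $L^p$, $1<p<\infty$, so it is bounded and tends to zero. The exponent of a tempered factor can be any number less than $1$. Thus we can take $P=1$ if one factor is tempered.

Otherwise take $P$ from (3) and (4), so that $P(A)v=U'v'+U''v''$. Since $\Ad(\ub^t\zb^s)A'=A'-(t+s)U'$, the argument of Lemma~\ref{lem:shear} increases $\eta'$ by $1$ for the vector $U'v'$. In the same way $\eta''$ increases by $1$ for $U''v''$, and we conclude as before.

\emph{Type} (II). For $\nb=\ub^t\zb^s$ put $|\nb|=|t|+|s|^{1/w}$. It is enough to prove a bound $C|\nb|^{-1-\eta}$, with $\eta>0$, for $|\nb|\ge1$. Write $\nb=\ab^\tau\nb_0\ab^{-\tau}$, with $e^\tau=|\nb|$. Then $\nb_0$ lies in a compact subset of $\exp\fn\setminus\{\mathbf e\}$.

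Let $\overline{\mathfrak p}$ be the sum of the non-positive eigenspaces of $\ad A$ on $\fh$, which is a minimal parabolic subalgebra. As the rank is one, $\nb_0$ belongs to the open Bruhat cell for $\overline{\mathfrak p}$. For $\tau\ge0$, the operator $\Ad(\ab^\tau)$ is bounded on $\overline{\mathfrak p}$. Conjugating the Bruhat decomposition of $\nb_0$ by $\ab^\tau$, we see that $\nb=\gb_1\ab^{-2\tau}\gb_2$ with $\gb_1,\gb_2$ bounded. By (1), matrix coefficients at $\nb$ are $O(|\nb|^{-\eta})$ for some $\eta>0$. If $\pi$ is tempered, any $\eta<\operatorname{tr}(\ad A|_\fn)$ will do. This trace is at least $2$, so we can take $P=1$.

If $\pi$ is not tempered, take $P$ from (3) and (4). We may assume that each $X_i$ is an eigenvector of $\ad A$. Let $X$ be one of them, with eigenvalue $j\ge1$. The parabolic subalgebras $\overline{\mathfrak p}$ and $\Ad(\nb_0^{-1})\overline{\mathfrak p}$ are distinct, hence opposite. So $X=X_0'+\Ad(\nb_0^{-1})X_0''$, with $X_0',X_0''\in\overline{\mathfrak p}$ bounded. Applying $\Ad(\ab^\tau)$ gives $|\nb|^jX=X'+\Ad(\nb^{-1})X''$, with $X',X''$ bounded. Therefore
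\[
|\nb|^j\langle\pi(\nb)Xv,\varphi\rangle=\langle\pi(\nb)X'v,\varphi\rangle-\langle\pi(\nb)v,X''\varphi\rangle=O(|\nb|^{-\eta}),
\]
which is the required bound.

\emph{Type} (III). We take $P=1$. Let $d=2w\ge3$, and choose $Y\in\fh$ with $(\ad U)^dY=Z$. Then $\Ad(\zb^s\ub^t)Y$ is a polynomial in $t$ whose leading term $t^dZ/d!$ does not depend on $s$. Hence the set $\{t:\|\Ad(\ub^t\zb^s)\|\le\lambda\}$ has measure at most $C\lambda^{1/d}$, uniformly in $s$. It follows that $\int_\R\|\Ad(\ub^t\zb^s)\|^{-2/5}\D t$ is bounded. Moreover, $\inf_t\|\Ad(\ub^t\zb^s)\|\to\infty$ as $s\to\infty$, because $U$ and $Z$ span a two-dimensional abelian algebra of nilpotent elements. The claim follows from (2) with $\eps=1/20$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:principal}.}
Decompose $L^2_0(M)$ as a direct integral of irreducible representations of $H$. Almost all of them are non-trivial on each simple factor, and almost all components of $f$ are smooth. The projection $E_{\rm p}$ decomposes accordingly. So does the non-negative form $\sigma$, by Lemma~\ref{lem:shear} and Fubini's theorem. In view of Lemma~\ref{lem:var}, it suffices to prove the estimate when $f$ is a smooth vector in a representation $\cH$ as in Lemma~\ref{lem:decay}, and $\sigma(Z^{N+1}f,Z^{N+1}f)=0$.

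Let $n=2N+1$. By \eqref{eq:sigma} and the Cauchy--Schwarz inequality,
\[
\sigma(Z^nf,\varphi)=(-1)^N\sigma(Z^{N+1}f,Z^N\varphi)=0\qquad\text{for all }\varphi\in\cH^\infty .
\]
Let $v=P(A)f$. Since $Z^nv=P(A-nw)Z^nf$, the second relation in \eqref{eq:sigma} gives $\sigma(Z^nv,\cdot)=0$ as well. By Lemma~\ref{lem:decay}, the functional $\varphi\mapsto\int_\R\langle\pi(\ub^t)v,\varphi\rangle\D t$ is continuous on $\cH^\infty$. Hence the function
\[
c(s)=\int_\R\langle\pi(\ub^t)v,\pi(\zb^{-s})v\rangle\D t
\]
is smooth, and $c^{(n)}(s)=\sigma(Z^nv,\pi(\zb^{-s})v)=0$. Thus $c$ is a polynomial. It tends to zero at $+\infty$, again by Lemma~\ref{lem:decay}. So $c(0)=0$, which means that
\begin{equation}\label{eq:small}
\|S_Tv\|=o(\sqrt T).
\end{equation}

Let $E$ be the spectral projection of $\Omega$ onto a compact subset of $(-\infty,-1/4)$. On its range $\nu=i\rho$, where the self-adjoint operator $\rho$ is bounded and bounded below by a positive constant. By Lemma~\ref{lem:ode}(a), with $\delta=1/4$, there are vectors $v_\pm$ such that
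\begin{align*}
e^{-s/2}\Phi_{Ef}(s)&=e^{i\rho s}v_++e^{-i\rho s}v_-,\\
e^{-s/2}\Phi_{Ev}(s)&=e^{i\rho s}P(\tfrac12-i\rho)v_++e^{-i\rho s}P(\tfrac12+i\rho)v_- .
\end{align*}
The second expression tends to zero by \eqref{eq:small}. The Ces\`aro limit of its squared norm is $\|P(\tfrac12-i\rho)v_+\|^2+\|P(\tfrac12+i\rho)v_-\|^2$. As $P$ has real roots, we get $v_\pm=0$. Hence $\Phi_{Ef}=0$ and $\|S_TEf\|\le C_{1/4}\|\Ub f\|$. We conclude by letting $E$ increase to $E_{\rm p}$.\qed

\section{Proof of the Main Result}\label{sec:main}

We treat the remaining projections in \eqref{eq:proj}. Lemma~\ref{lem:ode}(b), applied to increasing compact parts of the spectrum, gives $\|S_TE_{\rm d}f\|\le4\|\Ub f\|$.

\subsection{The complementary series.}
The spectrum in $[-1/4,-\delta]$ may be continuous, so there need not be a leading term in the ergodic integrals. We use subharmonicity instead.

\begin{lemma}\label{lem:comp}
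We have $\|S_TE_{\rm c}f\|\le C_\delta\|\Ub f\|$ for all $T>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ode}(a), it suffices to show that $\Phi=\Phi_{E_{\rm c}f}$ vanishes. On the range of $E_{\rm c}$ we have $0\le\nu\le1/2-\eta$, with $\eta>0$. So $\Phi$ extends to an entire function with values in $L^2(M)$, and
\begin{equation}\label{eq:growth}
\|\Phi(s)\|\le C(1+|s|)\begin{cases}e^{(1-\eta)\re s}&\text{if }\re s\ge0,\\ e^{\eta\re s}&\text{if }\re s\le0.\end{cases}
\end{equation}
By Proposition~\ref{prop:principal} and Lemma~\ref{lem:ode}, $\|K_f(s)-\Phi(s)\|=O(1+s)$ for $s\ge0$. The functions $K_f(s)$ are bounded in measure, hence so are the functions $\Phi(s)/(1+s)$. Thus $s^{-1}\log^+|\Phi(s)|$ tends to zero in measure as $s\to+\infty$. It is bounded in $L^2(M)$ by \eqref{eq:growth}, so it tends to zero in $L^1(M)$.

The power series of $\Phi$ defines, for almost every $x$, an entire function $\Phi(\cdot,x)$, whose maximum on any disc is square-integrable in $x$. Suppose that $\Phi(s_0)\ne0$, and choose a set $X$ of positive measure on which $|\Phi(s_0,x)|$ is bounded away from zero. The function
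\[
v(s)=\frac1{\mu(X)}\int_X\log|\Phi(s,x)|\D\mu(x)
\]
is subharmonic on $\C$, and $v(s_0)>-\infty$. Jensen's inequality gives $v(s)\le\log\|\Phi(s)\|+C$. We have also just seen that $v(s)\le o(s)$ as $s\to+\infty$.

It follows that $v(s)-\frac\eta2\re s-\log|1+s|$ is bounded above on the imaginary axis and on the positive real axis, and is at most $C(1+|s|)$ for $\re s\ge0$. By the Phragm\'en--Lindel\"of principle in the two quadrants, it is bounded above for $\re s\ge0$. Combining this with \eqref{eq:growth} for $\re s\le0$, we find that the mean of $v$ on the circle $|s-s_0|=R$ is at most $-cR+O(\log R)$, with $c>0$. This contradicts $v(s_0)>-\infty$.
\end{proof}

\subsection{The kernel of the Casimir operator.}
Let $f_0=E_0f$, which is real-valued and smooth for $G_\fs$. We have shown that $\|S_T(f-f_0)\|\le C\|\Ub f\|$. By \eqref{eq:GH}, $f-f_0$ has a real transfer function $h$ with $\|h\|\le C\|\Ub f\|$. Then $g_0=g-h$ is a measurable transfer function of $f_0$. Theorem~\ref{thm:A} is therefore a consequence of the following lemma.

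\begin{lemma}
We have $g_0\in L^2(M)$ and $\|g_0-\mu(g_0)\|\le C(\|f_0\|+\|\Ub^2f_0\|)$.
\end{lemma}

\begin{proof}
With $\Lambda$ as in Lemma~\ref{lem:ode}(c), define a linear map $\omega$ from $\fs$ to the real smooth vectors of $G_\fs$ by
\[
\omega(U)=f_0,\qquad \omega(A)=\Lambda f_0,\qquad \omega(\Ub)=-\Lambda^2f_0 .
\]
The relations $U\Lambda=A-1$ and $(A+1)\Lambda=-\Ub$ give
\begin{align*}
A\omega(U)-U\omega(A)&=Af_0-(A-1)f_0=\omega(U),\\
A\omega(\Ub)-\Ub\omega(A)&=-A\Lambda^2f_0+(A+1)\Lambda^2f_0=-\omega(\Ub),\\
U\omega(\Ub)-\Ub\omega(U)&=-(A-1)\Lambda f_0+(A+1)\Lambda f_0=2\omega(A).
\end{align*}
So $\omega$ is a Lie algebra cocycle. It integrates to a continuous cocycle $b$ on the universal cover $\widetilde G_\fs$, with values in the real functions of $L^2(M)$:
\[
b(\gb\gb')=b(\gb)+\pi(\gb)b(\gb'),\qquad b(\exp tX)=\int_0^t\pi(\exp rX)\omega(X)\D r .
\]
For $\lambda\in\R$, the formula $\pi_\lambda(\gb)=e^{-i\lambda b(\gb)}\pi(\gb)$ defines a unitary representation of $\widetilde G_\fs$ on $L^2(M)$. Since $b(\ub^t)=S_tf_0$, the vector $\varphi_\lambda=e^{i\lambda g_0}$ is fixed by $\pi_\lambda(\ub^t)$. By the Mautner phenomenon \cite{Moo}, it is fixed by all of $\widetilde G_\fs$. Hence $\|\pi(\gb)\varphi_\lambda-\varphi_\lambda\|\le|\lambda|\,\|b(\gb)\|$, and \eqref{eq:poincare} yields
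\[
\iint\bigl|e^{i\lambda g_0(x)}-e^{i\lambda g_0(y)}\bigr|^2\D\mu(x)\D\mu(y)=2\|\varphi_\lambda-\mu(\varphi_\lambda)\|^2\le C\lambda^2\bigl(\|f_0\|+\|\Lambda^2f_0\|\bigr)^2 .
\]
By Lemma~\ref{lem:ode}(c), $\|\Lambda^2f_0\|\le\|\Ub^2f_0\|$. We divide by $\lambda^2$ and let $\lambda\to0$. Fatou's lemma gives
\[
\iint|g_0(x)-g_0(y)|^2\D\mu(x)\D\mu(y)\le C(\|f_0\|+\|\Ub^2f_0\|)^2,
\]
which proves the lemma.
\end{proof}

\section{Classification of time-changes}\label{sec:tc}

An isomorphism between time-changes of mean one is an even Kakutani equivalence of the underlying flows. We can therefore use the theorem of Lindenstrauss and Wei \cite[Theorem~1.1]{LW}, together with the isomorphism rigidity of unipotent flows \cite{Wit,Rat90}, in the following form.

\begin{theorem}\label{thm:LW}
Assume that $\fs_1$ is not an ideal of $\fg_1$. Then every measurable isomorphism between time-changes of mean one of $\phi_1^t$ and $\phi_2^t$ has the form $\psi(x)=\Psi(x)\ub_2^{\tau(x)}$, where $\Psi$ is an affine conjugacy and $\tau$ is measurable.
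\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\fs_1$ were an ideal, $U_1$ would be extremal. So an isomorphism $\psi$ has the form given by Theorem~\ref{thm:LW}. Since it preserves the time-changed parametrisations,
\[
\int_0^t\alpha_1(x\ub_1^s)\D s=\int_{\tau(x)}^{t+\tau(x\ub_1^t)}\alpha_2(\Psi(x)\ub_2^s)\D s .
\]
This says that $f=\alpha_1-\alpha_2\circ\Psi\in W^\infty(M_1)$ has the transfer function
\begin{equation}\label{eq:tau}
g(x)=\int_0^{\tau(x)}\alpha_2(\Psi(x)\ub_2^s)\D s .
\end{equation}
By Theorem~\ref{thm:A}, $g\in L^2(M_1)$, and so \eqref{eq:crit} holds. Since $\alpha_2^{-1}$ is bounded, $|\tau|\le C|g|$ and $\tau\in L^2(M_1)$.

Conversely, if $f$ satisfies \eqref{eq:crit}, it has a transfer function $g$ by \eqref{eq:GH}. Then \eqref{eq:tau} defines $\tau$, and $x\mapsto\Psi(x)\ub_2^{\tau(x)}$ is the usual isomorphism between cohomologous time-changes, see \cite[\S9]{Kat}.
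\end{proof}

\begin{proof}[Proof of Corollary~\ref{thm:C}]
By Theorem~\ref{thm:B} with $\alpha_2=1$, a good time-change $\alpha$ is trivial if and only if $\alpha-1$ is a measurable coboundary. By Theorem~\ref{thm:A}, the real measurable coboundaries are the functions which satisfy
\[
\|S_Tf\|\le2C\bigl(\|f\|+\|\Ub f\|+\|\Ub^2f\|\bigr)\qquad\text{for all }T .
\]
Hence they form a closed subspace.

We claim that a rotation-invariant coboundary $f$ is zero. Decompose $L^2_0(M)$ into irreducible representations of $G_\fs$. Almost every non-zero component of $f$ is a spherical vector, and has the form $Uh$ with $h$ in the same representation. In the line model, $U$ acts as $\mathrm d/\mathrm dy$ and the spherical vector is $\varphi(y)=(1+y^2)^{-z}$. For the principal series we have $\re z=1/2$, the space is $L^2(\R)$, and no primitive of $\varphi$ is square-integrable. For the complementary series we have $1/2<z<1$, and the squared norm is $\int|\widehat h(\xi)|^2|\xi|^{1-2z}\D\xi$. It is infinite when $|\widehat h(\xi)|=|\widehat\varphi(\xi)/\xi|$, since $\widehat\varphi(0)>0$. This proves the claim.

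The rotation-invariant functions of mean zero in $C_c^\infty(M)$ form a space of infinite dimension, which meets the coboundaries only in $0$. Adding a small non-zero one to a trivial time-change makes it non-trivial. All the assertions follow.
\end{proof}

\section{Proof of Theorem~\ref{thm:E}}\label{sec:example}

We identify $x\in M$ with a unimodular lattice of row vectors in $\R^n$. Up to an automorphism of $G$ and the corresponding affine map of $M$, we may assume that
\[
v\ub^t=(v_1,v_2+tv_1,v_3,\dots,v_n).
\]
Write $v'=(v_1,v_3,\dots,v_n)$. Choose a non-zero real function $\chi\in C_c^\infty((1,2))$, and a real function $\kappa\in C_c^\infty(\R^{n-1})$ with $\kappa(0)=1$. Summing over the primitive vectors $v$ of the lattice $x$, we set
\[
f(x)=\sum_v\chi'(v_2)\kappa(v'),\qquad g(x)=\sum_v\frac{\chi(v_2)\kappa(v')}{v_1}.
\]
Both sums are locally finite. The function $g$ is defined on the invariant set of full measure formed by the lattices with no non-zero vector in the hyperplane $v_1=0$. Since $U$ acts on $\R^n$ as $v_1\partial/\partial v_2$, equation \eqref{eq:cob} holds on this set.

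The function $f$ and all its derivatives are Siegel transforms of functions in $C_c^\infty(\R^n\setminus\{0\})$. For $n\ge3$ they are square-integrable by Rogers' formula \cite{Rog}. For $n=2$ they have compact support. Indeed, if a lattice has a primitive vector $v$, all its vectors outside $\R v$ have length at least $1/|v|$. Hence $f\in W^\infty(M)$.

Choose $y$ with $\chi(y)\ne0$, and a lattice $x_0$ whose only primitive vectors in the hyperplane $v_1=0$ are $\pm(0,y,0,\dots,0)$. For $x$ near $x_0$, let $v(x)$ be the continuation of the vector $(0,y,0,\dots,0)$. Then
\[
g(x)=\frac{\chi(v_2(x))\kappa(v'(x))}{v_1(x)}+O(1).
\]
The function $x\mapsto v_1(x)$ is a submersion which vanishes at $x_0$, so $g$ is not integrable near $x_0$. By ergodicity, any other transfer function differs from $g$ by a constant.\qed

\appendix
\section{Subalgebras containing a non-extremal element}\label{sec:app}

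We prove Lemma~\ref{lem:H}. Suppose first that $U$ has non-zero components in at least two simple factors of $\fg$. Let $\fs'$ be the projection of $\fs$ to one of them, and $\fs''$ its projection to the sum of all the other factors. Then $\fh=\fs'\oplus\fs''$ is of type (I).

Otherwise $\fs$ lies in one simple factor, and we may assume that $\fg$ is simple. Suppose that $(\ad U)^3\ne0$. If the real rank is at least two, $\fh=\fg$ is of type (III). If it is one, the positive eigenvalues of $\ad A$ belong to a set of the form $\{c,2c\}$. One of them is $1$ and the largest is at least $3/2$. So $c=1$, and $\fh=\fg$ is of type (II).

It remains to treat the case $(\ad U)^3=0$, for which we use a construction of Tits \cite{Tit}. Let $\mathcal J$ be the space of $\fs$-equivariant linear maps $\fs\to\fg$, and let $1\in\mathcal J$ be the inclusion. We have $[U,[U,\fg]]=\{x(U):x\in\mathcal J\}$, so $\dim\mathcal J\ge2$. The module $\fs\otimes\fs$ has irreducible components of dimensions $5$, $3$ and $1$, and $\fg$ has none of dimension $5$. Hence, if $\kappa$ is the Killing form of $\fs$,
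\[
[x(X),y(Y)]=(x\cdot y)([X,Y])+\kappa(X,Y)D(x,y),
\]
where $x\cdot y$ is a commutative product on $\mathcal J$ with unit $1$. The bilinear map $D$ is skew-symmetric, takes values in the centraliser of $\fs$, and satisfies $D(1,\cdot)=0$. Consequently, if $z\notin\R1$ and
\[
z\cdot z=c\,1+c'z,
\]
then $\fh=\fs+z(\fs)$ is a subalgebra isomorphic to $\fs\otimes\R[y]/(y^2-c'y-c)$. It is of type (I) if $c>0$. If $c<0$ and $c'=0$, it is $\fsl_2(\C)$, of type (II). We show that one of these cases occurs.

The Killing form of $\fg$ takes the value $\kappa(X,Y)b(x,y)$ on the pair $x(X),y(Y)$, where $b$ is a symmetric bilinear form. By its invariance, $b(x\cdot y,z)$ is symmetric in $x,y,z$. Choose a Cartan involution $\theta$ of $\fg$ which preserves $\fs$. Then $x\mapsto\theta\circ x\circ\theta$ is an involutive automorphism of $\mathcal J$. The form $b$ is positive definite on its fixed space $\mathcal J^+$, which contains $1$, and negative definite on its $(-1)$-eigenspace $\mathcal J^-$.

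If $\mathcal J^+\ne\R1$, let $z$ maximise $b(z\cdot z,z)$ on the unit sphere of the orthogonal complement of $1$ in $\mathcal J^+$. By the Lagrange multiplier rule, $z\cdot z=c\,1+c'z$, and $c=b(z,z)/b(1,1)>0$. If $\mathcal J^+=\R1$, take any non-zero $z\in\mathcal J^-$. Then $z\cdot z\in\mathcal J^+$, so $z\cdot z=c\,1$ with $c=b(z,z)/b(1,1)<0$.\qed

\begin{thebibliography}{GWZ20}

\bibitem[AFR22]{AFR} M.~Artigiani, L.~Flaminio and D.~Ravotti, \emph{On rigidity properties of time-changes of unipotent flows}, arXiv:2209.01253.

\bibitem[BF14]{BF} A.~Bufetov and G.~Forni, \emph{Limit theorems for horocycle flows}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[Bur90]{Bur} M.~Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. \textbf{61} (1990).

\bibitem[CO75]{CO} W.~Casselman and M.~S.~Osborne, \emph{The $\fn$-cohomology of representations with an infinitesimal character}, Compositio Math. \textbf{31} (1975).

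\bibitem[C\'or82]{Cor} A.~C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier \textbf{32} (1982).

\bibitem[Cow79]{Cow} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979.

\bibitem[CHH88]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[DS17]{DS} D.~Dolgopyat and O.~Sarig, \emph{Temporal distributional limit theorems for dynamical systems}, J. Stat. Phys. \textbf{166} (2017).

\bibitem[Fef73]{Fef} C.~Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. \textbf{15} (1973).

\bibitem[FF03]{FF03} L.~Flaminio and G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. \textbf{119} (2003).

\bibitem[FF18]{FF19} L.~Flaminio and G.~Forni, \emph{Orthogonal powers and M\"obius conjecture for smooth time changes of horocycle flows}, arXiv:1811.04652.

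\bibitem[FK21]{FK} G.~Forni and A.~Kanigowski, \emph{Counterexamples to a rigidity conjecture}, arXiv:2108.09584.

\bibitem[FU12]{FU} G.~Forni and C.~Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. \textbf{6} (2012).

\bibitem[GWZ20]{GWZ} L.~Guth, H.~Wang and R.~Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020).

\bibitem[Kat03]{Kat} A.~Katok, \emph{Combinatorial constructions in ergodic theory and dynamics}, Amer. Math. Soc., 2003.

\bibitem[KS09]{KS} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$}, J. Eur. Math. Soc. \textbf{11} (2009).

\bibitem[KM99]{KM} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[Kna86]{Kna} A.~W.~Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.

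\bibitem[LW25]{LW} E.~Lindenstrauss and D.~Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.

\bibitem[Mar77]{Mar} B.~Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. \textbf{105} (1977).

\bibitem[Moo80]{Moo} C.~C.~Moore, \emph{The Mautner phenomenon for general unitary representations}, Pacific J. Math. \textbf{86} (1980).

\bibitem[NW26]{NW} H.-H.~Nguyen and D.~Wei, \emph{Rigidity of time changes of $\fsl_2$-induced unipotent flows on finite volume quotients}, arXiv:2611.15182.

\bibitem[Oh02]{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).

\bibitem[Ram09]{Ram} F.~A.~Ram\'irez, \emph{Cocycles over higher-rank abelian actions on quotients of semisimple Lie groups}, arXiv:0911.5369.

\bibitem[Rat86]{Rat86} M.~Ratner, \emph{Rigidity of time changes for horocycle flows}, Acta Math. \textbf{156} (1986).

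\bibitem[Rat87]{Rat87} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987).

\bibitem[Rat90]{Rat90} M.~Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. \textbf{165} (1990).

\bibitem[Rav20]{Rav1} D.~Ravotti, \emph{Polynomial mixing for time-changes of unipotent flows}, arXiv:2011.11213.

\bibitem[Rav21]{Rav2} D.~Ravotti, \emph{Asymptotics and limit theorems for horocycle ergodic integrals \`a la Ratner}, arXiv:2107.02090.

\bibitem[Rog55]{Rog} C.~A.~Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955).

\bibitem[Sim18]{Sim} L.~D.~Simonelli, \emph{Absolutely continuous spectrum for parabolic flows/maps}, Discrete Contin. Dyn. Syst. \textbf{38} (2018).

\bibitem[Tan20]{Tang} S.~Tang, \emph{New time-changes of unipotent flows on quotients of Lorentz groups}, arXiv:2009.06552.

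\bibitem[TVV98]{TVV} T.~Tao, A.~Vargas and L.~Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem[Tit62]{Tit} J.~Tits, \emph{Une classe d'alg\`ebres de Lie en relation avec les alg\`ebres de Jordan}, Indag. Math. \textbf{24} (1962).

\bibitem[Wan12]{Wang} Z.~J.~Wang, \emph{Cohomological equation and cocycle rigidity of parabolic actions in $\SL(n,\R)$}, arXiv:1211.0777.

\bibitem[Wit85]{Wit} D.~Witte, \emph{Rigidity of some translations on homogeneous spaces}, Invent. Math. \textbf{81} (1985).

\end{thebibliography}

\end{document}
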